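\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\sD}{\mathsf D}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}

\title{Gibbs Measures of Hard Disk Mixtures in the Plane:\\ A First Order Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider non-overlapping disks in the Euclidean plane. Each disk carries its radius as a mark, and exclusion is the only interaction. We construct a finite set of radii and activities for which the pressure is not differentiable and two translation invariant Gibbs measures coexist. Disks of radius one are almost absent in the first measure and almost close packed in the second. To our knowledge, this is the first proof of phase coexistence for hard spheres in a Euclidean space. The number of radii is very large, and the case of a single radius remains open.

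\medskip\noindent\emph{Keywords:} hard disks, marked configuration spaces, Gibbs measures, phase transition, depletion, circle packing.
\end{abstract}

\section{Introduction}

This paper is concerned with the equilibrium states of hard disks in $\mathbb R^2$. A particle has a position $x$ and a mark $r_x$, its radius, taken from a finite set $\cR$. Disks of radius $r$ have activity $z_r>0$. The whole interaction consists of the constraint
\begin{equation}\label{hc}
|x-y|\ge r_x+r_y .
\end{equation}
There is no attraction and no temperature. Such a mixture is called \emph{additive}, since the exclusion distance is the sum of the radii.

Let $\mathcal G$ be the set of Gibbs measures of a marked particle system. Conache, Daletskii, Kondratiev and Pasurek \cite{CDKP} single out three problems:
\begin{itemize}
\item[(\textbf E)] to show that $\mathcal G\neq\emptyset$;
\item[(\textbf U)] to find conditions under which $\mathcal G$ has one element;
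\item[(\textbf M)] to find conditions under which it has several.
\end{itemize}
They solve (E), and (U) at low density, for a class of systems with unbounded spins, and they stress how few continuum models are known to have a phase transition. For hard spheres, (E) and (U) at low activity are classical \cite{Ru69}; see \cite{GJ} for the best current range of (U). Problem (M) for hard spheres has been open since the simulations of Alder and Wainwright \cite{AW}. Its version for additive mixtures goes back to Lebowitz and Rowlinson \cite{LR}, who found no demixing in the Percus--Yevick approximation. Biben and Hansen \cite{BH} later predicted demixing for very unequal sizes.

We solve (M) for a specially constructed additive mixture of finitely many kinds of disks (Theorem \ref{main}).

The known continuum transitions rest on ingredients that \eqref{hc} does not have. These include a non-additive or spin-dependent interaction \cite{Ru71,GH,DKK}, Kac potentials \cite{LMP,HJLP}, saturated many-body interactions \cite{DR}, and specially designed radial potentials \cite{OAI}. Among purely hard systems, transitions have been proved for a lattice mixture \cite{FL}, for particles with interlocking shapes \cite{BLRW}, and recently for disks in the hyperbolic plane \cite{BMP}. The last result is the closest to ours. Its geometry is non-amenable, whereas a Euclidean proof has to compare the cost of an interface with the fluctuations of a much larger bulk.

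The difficulty is that a dense phase of disks has a continuum of positions and orientations, and no convergent expansion for it is known. We avoid describing this phase. The proof has three parts.

First, a dilute gas of tiny disks makes all other disks sticky, by the depletion effect \cite{AO}. Chains of small disks, which fit exactly into the cusp between two prescribed radii and no others, then make the stickiness selective. In this way we produce an effective attraction of constant depth and positive width between the largest disks.

Second, Euler's formula shows that a free surface of the resulting crystal has a cost proportional to its length. On the other hand, two crystals in arbitrary relative position can be joined at a much smaller cost, by a conformal image of the triangular packing with a few cone points.

Third, we cut independent samples of the system along their interfaces and paste the dense parts together, and likewise the dilute parts. An entropy inequality then yields a Peierls estimate in which the unknown bulk free energy cancels exactly.

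Several ideas are borrowed. The use of Euler's formula for sticky disks comes from \cite{HR,DF}. The relation between conformal maps and hexagonal packings is due to Thurston, see \cite{RS}, and our junction imitates the pentagon--heptagon junction of nanotubes. The entropy step is a form of Shearer's inequality \cite{CGFS}. It replaces the chessboard estimate in the forbidden gap argument of \cite{KS}, which is also used in \cite{HJLP}. For cluster expansions of a solvent around large particles see \cite{JT}.

Section \ref{s2} contains the definitions and the main result. In Section \ref{s3} we construct the mixture and state the energy estimates. Section \ref{s4} deals with pasting, and Section \ref{s5} with the proof of the theorem. Four technical lemmas are proved in Section \ref{s6}.

\section{The model and main results}\label{s2}

\subsection{Marked configurations and Gibbs measures}

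A configuration $\gamma$ is a locally finite set of points $(x,r_x)\in\mathbb R^2\times\cR$. We denote a disk by its centre $x$, and write $\gamma_\Lambda$ for the part of $\gamma$ with centres in $\Lambda$. A configuration satisfying \eqref{hc} is a \emph{packing}. The Lebesgue--Poisson measure on finite configurations is given by
\[
\int f\,d\lambda_z=\sum_{n\ge0}\frac1{n!}\sum_{r_1,\dots,r_n\in\cR}z_{r_1}\cdots z_{r_n}\int f(\{(x_i,r_i)\}_{i\le n})\,dx_1\cdots dx_n .
\]
We write $\lambda$ when all $z_r=1$. A probability measure on packings belongs to $\mathcal G(z)$ if, for every bounded $\Lambda$, the conditional law of $\gamma_\Lambda$ given $\gamma_{\Lambda^c}$ is proportional to $\mathbf 1\{\gamma_\Lambda\cup\gamma_{\Lambda^c}\text{ is a packing}\}\,\lambda_z(d\gamma_\Lambda)$. The \emph{pressure} is
\[
P(z)=\lim|\T|^{-1}\log\lambda_z(\text{packings of }\T),
\]
where $\T$ is a square torus whose side tends to infinity. The limit exists and is convex in $(\log z_r)$, see \cite{Ru69}.

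\subsection{Notations}

The \emph{gap} between two disks is $g(x,y)=|x-y|-r_x-r_y$. Its \emph{midpoint} is the midpoint of the shortest segment joining the two disks. We identify $\mathbb R^2$ with $\mathbb C$ and put $\LL=2\mathbb Z+2e^{i\pi/3}\mathbb Z$. This lattice has density $1/(2\sqrt3)$, which is the close packing density of unit disks. We often use the following fact:
\begin{equation}\label{three}
\text{a ball of radius $r/7$ meets at most two disks of a packing with all radii $\ge r$.}
\end{equation}
Indeed, otherwise three points at mutual distances at least $2r$ would lie in a ball of radius $8r/7<2r/\sqrt3$.

The parameters are chosen in the order
\[
\alpha;\qquad \vt;\qquad \rho,\ M,\ w,\ D,\ p;\qquad \ell;\qquad \eps;\qquad \text{the keys};\qquad \delta;\qquad L .
\]
Each of them may depend on all previous ones. Constants $K$ depend at most on $\alpha$. Constants $C$ may depend on the parameters up to $p$, but \emph{not on $\ell$ or later parameters}. The symbol $o(1)$ refers to $\delta\to0$ and is uniform in large $L$ and in the configuration.

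\subsection{Main results}

\begin{theorem}\label{main}
For every $\alpha\in(0,1/4)$ there exist a finite set of radii $\cR\ni1$ and activities $z=(z_r)_{r\in\cR}$ with the following properties.
\begin{enumerate}
\item[(i)] The one-sided derivatives of the pressure with respect to $\log z_1$ satisfy
\[
\partial^-P(z)\le\frac{\alpha}{2\sqrt3},\qquad \partial^+P(z)\ge\frac{1-\alpha}{2\sqrt3}.
\]
\item[(ii)] The set $\mathcal G(z)$ contains two translation invariant measures in which the disks of radius $1$ have densities $\partial^-P(z)$ and $\partial^+P(z)$, respectively.
\end{enumerate}
\end{theorem}

\subsection{Comments}

\textbf{1.} The radii range over many scales, and we make no attempt to bound their number. The theorem says nothing about one or two kinds of disks. Dimension two is used in Lemmas \ref{junction}, \ref{band} and \ref{euler}, and the case $d\ge3$ is not covered.

\textbf{2.} Only $z_1$ has to be tuned exactly. Keep the activity of the smallest disks fixed and multiply the activities of the other non-unit disks by arbitrary factors in $[1/2,2]$. This only changes the remainder in Lemma \ref{solvent} by $o(1)$, so the conclusion holds for some value of $z_1$.

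\textbf{3.} We do not claim that the dense phase has long range order. The proof does not need to decide this.

\section{Construction of the mixture and energy estimates}\label{s3}

\subsection{Main disks and linkers}

The largest disks will be able to join any two triangular lattices with few defects.

\begin{lemma}\label{junction}
There is an absolute constant $K_0$ with the following property. Let $\vt>0$ be small, and put $r_-=\vt^{1/6}/K_0$ and $r_+=K_0\vt^{-1/6}$. Let $\rho>0$ be small enough, and let $\cR_0\subset[r_-,r_+]$ be finite and $\rho/20$-dense in this interval. Then there are $M$ and $w\ge100r_+$ such that, for any two isometric copies $\LL_\pm$ of $\LL$, some packing of the plane with radii in $\cR_0$ satisfies:
\begin{enumerate}
\item[(i)] in the half-planes $\pm\im x\ge w-10$ the centres are the points of $\LL_\pm$, and the radii are within $\rho/10$ of $1-\rho/4$;
\item[(ii)] every gap either lies in $[\rho/4,3\rho/4]$ or exceeds $4\rho$;
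\item[(iii)] each disk has at most six gaps of the first kind, and in any vertical strip of width $M$ all but $K\vt^{5/6}M$ disks have exactly six.
\end{enumerate}
\end{lemma}

We take $\rho$ with $\sqrt{\rho r_+}$ much smaller than $r_-$. We choose $\rho$ and $\cR_0\ni1$ so that the numbers $1/\rho$ and $1/r$, $r\in\cR_0$, are linearly independent over $\mathbb Q$. Next we choose a multiple $D$ of $M$ and a number $p\in(0,1)$ such that
\begin{equation}\label{Dp}
wr_+/r_-^2\le\vt D,\qquad pw/r_-^2\le\vt .
\end{equation}
Put $R=100(D+w)$, and let $B^+$ denote the $R$-neighbourhood of a set $B$. The length $\ell$ is a large multiple of $D$, to be fixed in Section \ref{s5}. The number $\eps>0$ is small in terms of everything so far. In particular, $C\ell^2\sqrt\eps\le1/2$ for all constants $C$ that occur below.

Disks with radii in $\cR_0$ are \emph{main disks} and have \emph{level} $0$. Disks of radius $\rho$ are \emph{linkers} and have level $1$. Below we add \emph{keys} of levels $2,\dots,J$, whose radii decrease rapidly with the level. Linkers and keys are called \emph{auxiliary}.

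Each level $j$ has a tolerance $h_j$, with $\eps=h_0=h_1>h_2>\dots>h_J$. Two disks of levels $i\le j$ \emph{touch} if their gap is at most $h_j$. For an auxiliary disk $y$ we use the following terms.
\begin{itemize}
\item Its \emph{walls} are the disks of lower level that touch it. Its \emph{neighbours} are the disks of its own level that touch it.
\item It is a \emph{bridge} if it has two walls.
\item A key is \emph{inner} if it is a bridge and has two neighbours that are bridges.
\end{itemize}

Two main disks are \emph{linked} if their gap is at most $3\rho$. By \eqref{three}, the segments joining linked centres form a plane graph, and a linker has at most two walls. The walls of a bridging linker are linked. At most two circles of a given radius are externally tangent to two given disks. By compactness, a linked pair therefore has at most two bridging linkers when $\eps$ is small.

\subsection{Keys}

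Depletion will give two tangent disks a binding energy proportional to
\[
e(r,r')=(1/r+1/r')^{-1/2}.
\]
We want to increase this energy for the \emph{selected pairs} of radii, which are $\{1,1\}$ and $\{\rho,r\}$ with $r\in\cR_0$, and for no others. Put $\eta=\eps/1000$.

\begin{lemma}\label{band}
Let $\cR'$ be a finite set of radii, let $a,b\in\cR'$, and put $s=1/a+1/b$. Assume that
\begin{equation}\label{generic}
1/a'+1/b'\ne m^2s\quad\text{for all pairs $\{a',b'\}\ne\{a,b\}$ from $\cR'$ and all }m\in\mathbb N .
\end{equation}
For a large real $u$, add a level of keys with curvatures
\[
k_i=s(u+i)^2-\frac1{abs},\qquad 1\le i\le n=\lfloor\eta u\rfloor ,
\]
and let $\bar r=1/k_1$. If the tolerance of this level is small enough, then the following holds in every packing.
\begin{enumerate}
\item[(i)] A key has at most two walls. If it has $0$, $1$ or $2$ walls, it has at most $6$, $4$ or $2$ neighbours, respectively. Neighbouring bridges have the same walls.
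\item[(ii)] Two disks of radii $a,b$ are the walls of at most $2n$ inner keys. Any other two disks are the walls of at most $N(\cR')$ inner keys, where $N(\cR')$ does not depend on $u$.
\end{enumerate}
Moreover, each of the two cusps between tangent disks of radii $a,b$ can hold a chain of $n$ keys, each tangent to both disks and to the next key. These chains lie at distances between $\sqrt{\bar r/s}$ and $3\sqrt{\bar r/s}$ from the point of tangency.
\end{lemma}

Fix $\nu>0$ with $\nu\sqrt{r_+}\le\eps/10$. For a level $j$ produced by Lemma \ref{band}, put $A_j=(1+\eta)\nu\sqrt{\bar r_j}$. We assign a \emph{capacity} $c$ to each pair of radii:
\[
\begin{array}{ll}
c=1 & \text{for a linker and a main disk},\\
c=p & \text{for two unit disks},\\
c=\eps & \text{for two linkers, and for any other two main disks},\\
c=A_j & \text{for a key of level $j$ and a disk of lower level},\\
c=A_j/\sqrt2 & \text{for two keys of level $j$}.
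\end{array}
\]
In the last two cases, for large $u$,
\begin{equation}\label{cap}
(1-3\eta)\,c\le\nu e\le c/(1+\eta).
\end{equation}

As $u\to\infty$ we have $A_j\to0$ and $n_jA_j/20\to G_{ab}:=\eta(1+\eta)\nu e(a,b)/20\le\eps/10$. For each selected pair choose an integer $m_{ab}$ such that
\begin{equation}\label{mab}
c(a,b)-\eps\le\nu e(a,b)+m_{ab}G_{ab}\le c(a,b)-\eps/2 .
\end{equation}
We add $m_{ab}$ levels for the pair $\{a,b\}$, which determines $J$. The levels are added one at a time, with $\cR'$ the set of all radii already present. At step $j$ we take $u$ so large that $\bar r_j$ is much smaller than $h_{j-1}$, and that
\begin{equation}\label{small}
A_j,\quad N(\cR')A_j,\quad |n_jA_j/20-G_{ab}|\quad\text{are all less than}\quad \frac1{10J}\min\{\eps,\eta A_2,\dots,\eta A_{j-1}\}.
\end{equation}
We then take $h_j$ much smaller than $\bar r_j$. In particular, the two walls of a key always touch each other.

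Condition \eqref{generic} holds initially, for all selected pairs, by linear independence. A sum of two curvatures involving a new key is a non-constant polynomial in $u$. Hence \eqref{generic} is preserved if $u$ avoids a countable set.

\subsection{Local form of the energy}

Let $0<\delta\le h_J/2$. For a packing of main and auxiliary disks on a torus $\T$, put
\[
\Omega(\gamma)=\sum_x\mu_x-\sum_{\{x,y\}}V(x,y),\qquad V(x,y)=\nu\,e(r_x,r_y)\Big(1-\frac{g(x,y)}{2\delta}\Big)_+^{3/2},
\]
where
\[
\mu_x=3+3p\ \ \text{(main disks)},\qquad \tfrac32+3\eps\ \ \text{(linkers)},\qquad \big(2+\tfrac1{\sqrt2}-\tfrac1{40}\big)A_j\ \ \text{(keys of level $j$)}.
\]
We split $\Omega$ into local terms, all but one of which are non-negative.

\emph{Pairs.} For a touching pair put
\[
v(x,y)=c(r_x,r_y)-V(x,y)-\sum_j\frac{A_j}{40}\,\#\{\text{inner keys of level $j$ with walls }x,y\}.
\]
By Lemma \ref{band}(ii) and \eqref{cap}--\eqref{small}, $v\ge0$. For a linked pair put
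\[
v'(x,y)=1-\tfrac12\#\{\text{linkers with walls }x,y\}\ge0 .
\]

\emph{Shares.} We divide the capacity of each touching pair between its two disks. If the levels differ, the disk of higher level takes all of it. If the levels are equal, each disk takes half, with two exceptions. A unit disk takes nothing from a pair with a non-unit main disk, which takes all. If exactly one of two neighbouring keys of level $j$ is a bridge, it takes $A_j/20$ less than half, and the other takes $A_j/20$ more. Let $c_x$ be the sum of the shares of $x$.

\emph{Keys.} Put $u_x=\mu_x-c_x+\frac1{40}A_j\mathbf 1\{x\text{ is inner}\}$. Then $u_x=0$ for inner keys. By Lemma \ref{band}(i), the value of $u_x/A_j$ is at least $1/40$ for the other bridges, at least $0.067$ for keys with one wall, and at least $0.26$ for keys with no wall. Thus
\begin{equation}\label{ukey}
A_j/40\le u_x\le3A_j\qquad\text{for all keys that are not inner.}
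\end{equation}

\emph{Linkers.} Put $u_x=\mu_x-c_x+\frac12\mathbf 1\{x\text{ is a bridge}\}$. A linker has at most six neighbours, so
\begin{equation}\label{ulink}
0\le u_x\le3\eps\ \ \text{for bridges},\qquad \tfrac12\le u_x\le2\ \ \text{otherwise}.
\end{equation}

\emph{Main disks.} Put $u_x=0$ and $p_x=3p-c_x$, and let $\deg x$ be the number of disks linked to $x$. Call $x$ \emph{perfect} if it is a unit disk touching six unit disks, and \emph{imperfect} otherwise. Then $p_x=0$ for perfect disks, and $p/2\le p_x\le3p$ for imperfect ones.

Let $q_x\ge0$ be $u_x$ plus one half of each term $v$ and $v'$ involving $x$. Adding up the definitions gives
\begin{equation}\label{dec}
\Omega=\sum_x\Omega_x,\qquad \Omega_x=\begin{cases}3-\frac12\deg x+p_x+q_x&\text{for main disks},\\ q_x&\text{for auxiliary disks.}\end{cases}
\end{equation}
Each $\Omega_x$ depends only on the disks within distance $5r_+$ of $x$.

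The terms $q_x$ can be made almost zero. We \emph{lock} a selected pair of tangent disks by inserting the two chains of Lemma \ref{band} for each of its $m_{ab}$ levels. Chains of different levels do not touch. After locking, the term $v$ of the pair is at most $2\eps$, by \eqref{mab} and \eqref{small}. The end keys contribute at most $\sum_j12A_j\le2\eps$. By \eqref{cap}, the contacts of keys contribute at most $\sum_j6n_j\cdot3\eta A_j\le\eps$.

Now take two main disks with gap at most $\rho$. We \emph{decorate} them by inserting the two linkers tangent to both and locking the four new contacts. If they are tangent unit disks, we lock their own contact too. The decoration lies within $r_-/100$ of the midpoint of the gap, and the terms $u,v,v'$ belonging to it sum to at most $K\eps$. By \eqref{three}, it does not touch any other main disk or the decoration of any other pair.

We need this construction to occupy positive volume in phase space. If the gap lies in $[\rho/10,\rho]$, contract the two centres by the factor $(1+\delta^2)^{-1}$, decorate, and dilate all centres back by $1+\delta^2$. Every tangency becomes a gap of order $\delta^2$. For small $\delta$ this gives the following property:
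\begin{equation}\label{deco}
\begin{array}{c}\text{if every centre is moved by at most $\delta^3$, the decorated pair is still a packing,}\\ \text{and its terms $u,v,v'$ still sum to at most $K\eps$.}\end{array}
\end{equation}
The same holds for the decorated lattice $\LL$ of unit disks, dilated by $1+\delta^2$.

\subsection{Defects}

Let $T=T(\gamma)$ be the union of the triangular faces of the graph of linked pairs. For a main disk $x$, let $b_x$ be the number of edges at $x$ that do not have such a face on both sides. For auxiliary disks put $b_x=p_x=0$. Define
\[
\sD(\Lambda)=\sum_{x\in\gamma_\Lambda}\big(b_x/8+p_x+q_x\big),\qquad \Omega(\Lambda)=\sum_{x\in\gamma_\Lambda}\Omega_x .
\]

\begin{lemma}\label{euler}
For every Borel set $\Lambda\subset\T$,
\[
\Omega(\Lambda)\ge\sD(\Lambda)-C\,\sD\big((\partial\Lambda)^+\big)-C\eps\,|(\partial\Lambda)^+| .
\]
In particular, $\Omega(\gamma)\ge\sD(\T)\ge0$.
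\end{lemma}

Call a ball of radius $R/2$ \emph{defective} if it contains the centre of an imperfect main disk. Call it \emph{empty} if it contains no centre of a main disk, and \emph{crystalline} in the remaining case. A defective ball $B$ has $\sD(B)\ge p/2$.

In a crystalline ball, the main centres in the concentric ball of radius $R/3$ match the points of a copy of $\LL$ up to an error $\rho/100$. For zero tolerance this is clear, since a perfect disk and its six tangent disks determine the lattice, and the lattice propagates through the ball. For small $\eps$ it follows by compactness. Consequently, in the concentric ball of radius $R/4$ all main disks have degree $6$, and this ball is contained in $T$.

\subsection{The solvent}

The last species, the \emph{solvent}, has radius $\delta$ and activity $\zeta=\delta^{-7/4}$. This completes the set $\cR$. Put
\[
\beta=\frac{16}{3\nu}\,\zeta\delta^{3/2}=\frac{16}{3\nu}\,\delta^{-1/4},
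\]
so that $\log(1/\delta)=o(\beta)$. From now on $\gamma$ denotes the configuration without the solvent.

\begin{lemma}\label{solvent}
The activities of the non-unit main disks and of the auxiliary disks, and a number $z_1^0$, can be chosen so that the following holds for $z_1=z_1^0e^{\beta t}$, $t\in\mathbb R$. On a large torus, the partition function of the mixture is the partition function of the pure solvent times
\[
Z=\int_{\rm packings}e^{-H(\gamma)}\lambda(d\gamma),\qquad H=\sum_xH_x,\qquad H_x=\beta\big(\Omega_x-t\mathbf 1\{r_x=1\}+E_x\big).
\]
The terms $E_x$ are translation covariant and satisfy $|E_x|=o(1)$. If two packings agree within distance $d\ge10r_+$ of $x$, their values of $E_x$ differ by at most $o(1)e^{-d}$.
\end{lemma}

We write $\mathbb P$ for the probability measure $Z^{-1}e^{-H}\lambda$ on packings, and $H_\gamma(\Lambda)=\sum_{x\in\gamma_\Lambda}H_x$. The empty packing gives $Z\ge1$. From now on $|t|\le\sqrt\eps$.

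\section{Pasting of configurations}\label{s4}

Let $\T$ have side $L\ell$, and divide it into $L^2$ square cells of side $\ell$. For a random configuration with density $f$ relative to $\lambda$, put $\Ent=-\int f\log f\,d\lambda$. The variational principle states that
\begin{equation}\label{var}
\log Z\ge\Ent(Y)-\mathbb EH(Y)
\end{equation}
for every random packing $Y$.

Let $\gamma^1,\gamma^2,\dots$ be random packings, and let each cell $Q$ be given a non-random index $j(Q)$. Put $X=\bigcup_Q\gamma_Q^{j(Q)}$. An edge between cells with different indices is a \emph{seam}. The configuration $X$ may violate \eqref{hc} along the seams. We repair it in one of two ways, labelled by $q=1$ for dense samples and $q=0$ for dilute ones. Put $W_0=T$ and $W_1=\T\setminus T$. For an edge $e$ define
\begin{equation}\label{Psi}
\Psi_q(e,\gamma)=K\vt^{5/6}\ell+K\operatorname{length}\big(e\cap W_q(\gamma)\big)+C\big(1+\sD_\gamma(e^+)\big).
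\end{equation}

\begin{proposition}\label{paste}
For suitable $K$ and $C$ in \eqref{Psi}, for small $\delta$, and for each $q\in\{0,1\}$,
\[
\log Z\ge\Ent(X)-\sum_Q\mathbb EH_{\gamma^{j(Q)}}(Q)-\beta\sum_{(Q,e)}\mathbb E\Psi_q\big(e,\gamma^{j(Q)}\big),
\]
where the last sum runs over all cells $Q$ and all seams $e$ on their boundary.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the union of the seams. We construct a packing $Y$ and apply \eqref{var}.

\emph{Step 1: deletion.} In each $\gamma^j$, delete the main disks with centres within distance $w$ of $\Sigma$. Then, level after level, delete the bridges that have lost a wall, and the auxiliary disks within distance $w+10r_+$ of $\Sigma$ that were not bridges. Keep the survivors that lie in cells of index $j$.

Pass from an auxiliary disk to one of its auxiliary walls, and repeat. The levels decrease, so the total displacement is at most $K\rho$. This has two consequences. First, nothing survives within distance $w-2r_+$ of $\Sigma$, so the survivors from different samples form a packing and do not touch. Second, every auxiliary survivor within distance $w+9r_+$ of $\Sigma$ lies within $r_-/50$ of the midpoint of the gap between two linked surviving main disks.

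A surviving pair keeps all its bridges. Hence its terms $v,v'$ do not change, and surviving inner keys remain inner. By \eqref{ukey} and \eqref{ulink}, any other term $u_x$ is multiplied by at most $120$, or increases by at most $3\eps$. The second possibility concerns only bridging linkers, of which there are at most $C$ per unit area. No term changes farther than $w+20r_+$ from $\Sigma$. Therefore $\sum q_x$ increases by at most
\[
\sum_{(Q,e)}\big(120\,\sD_{\gamma^{j(Q)}}(e^+)+C\eps\ell\big).
\]
The constants here do not depend on the keys.

\emph{Step 2: insertion.} Split each seam into segments of length $D$, and disregard those within distance $R$ of its ends. For each remaining segment consider the ball of radius $R/2$ about its midpoint, in each of the two adjacent samples. If $q=1$ and both balls are crystalline, we \emph{glue} the segment as follows.

Take the packing of Lemma \ref{junction} for the two lattices, with the seam as the real axis. Insert those of its disks whose centres lie within distance $w+1$ of the seam and project onto the segment at least $2r_+$ from its ends. Omit those whose centres are within distance $1$ of the centre of a surviving main disk. All new linked pairs have gaps in $[\rho/10,\rho]$. Decorate them as in \eqref{deco}. By Step 1 and \eqref{three}, no new disk touches an old auxiliary disk. Finally, move each new centre by an independent uniform vector of length at most $\delta^3$. The result is a packing $Y$. The new decorations add at most $C\eps\ell$ per seam to $\sum q_x$.

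\emph{Step 3: main disks.} By \eqref{Dp}, $\sum p_x$ increases by at most $K\vt\ell$ per seam. It remains to compare the terms $3-\frac12\deg x$. Near the ends of a seam their sum changes by at most $C$. For the other disks, we distinguish three kinds of segments.
\begin{itemize}
\item The segment is glued. The old terms vanish. The new terms vanish, except at the defects of the junction and near the two ends of the segment. By Lemma \ref{junction}(iii) and \eqref{Dp}, they sum to at most $K\vt^{5/6}D$.
\item One of the two balls is defective. The change is at most $C$, and that ball has $\sD\ge p/2$.
\item Neither ball is defective and the segment is not glued. The old terms vanish. The new terms sum to at most $KD$, and they vanish if both balls are empty. If $q=0$ and one ball is crystalline, the segment lies in $W_0$ for that sample. If $q=1$, one ball is empty, and the segment lies in $W_1$ for that sample.
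\end{itemize}
All these contributions are bounded by the corresponding terms of \eqref{Psi}. The term with $t$ changes by at most $C\ell\sqrt\eps\le1$ per seam. By Lemma \ref{solvent}, $\sum E_x$ changes by $o(1)$ per seam.

\emph{Step 4: entropy.} The packing $Y$ arises from $X$ by deleting and adding points in $\Sigma^+$. Let $n$ be the largest number of disks that a packing can have in $\Sigma^+$. Given all previous choices, the added points have density at most $m=(\pi\delta^6)^{-n}$ relative to $\lambda$. Thus the conditional law of $Y$ given $X$ is a kernel $\mathsf K$ bounded by
\[
m\sum_{\xi\subset X_{\Sigma^+}}\int\delta_{(X\setminus\xi)\cup\xi'}\ \lambda(d\xi'),
\]
where $\xi'$ runs over configurations in $\Sigma^+$. Integrating over $X$ gives $\lambda\mathsf K\le m\,2^ne^{|\cR||\Sigma^+|}\lambda$ on packings. Relative entropy does not increase under a kernel. Hence
\[
\Ent(Y)\ge\Ent(X)-\log\big(m\,2^ne^{|\cR||\Sigma^+|}\big).
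\]
The loss is $O(\log(1/\delta))=o(\beta)$ per seam, which completes the proof.
\end{proof}

\section{Multiplicity of Gibbs measures}\label{s5}

\subsection{Lattice representation}

Denote the cells by $Q_k$, $k\in(\mathbb Z/L\mathbb Z)^2$. Distances between cells are taken in the maximum norm, and cells at distance $1$ are adjacent. Put $\sigma_k=1$ if $|T\cap Q_k|\ge\ell^2/2$, and $\sigma_k=0$ otherwise. A cell is a \emph{seed} if $\sD(Q_k)>\vt^{1/2}\ell$. It is \emph{bad} if there is a seed within distance $5$, and \emph{good} otherwise.

Let $Q_k$ be good, and let $Q_k^*$ be the block of $9\times9$ cells centred at it. Every edge in $\partial T$ has length at most $3r_+$ and is counted by $b_x$ at its endpoints. Thus $\partial T\cap Q_k^*$ has length at most $Kr_+\vt^{1/2}\ell\le K\vt^{1/3}\ell$. The relative isoperimetric inequality in a square shows that, for small $\vt$, $\sigma$ is constant on $Q_k^*$ and
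\begin{equation}\label{good}
|W_{\sigma_k}\cap Q_k^*|\le K\vt^{2/3}\ell^2,\qquad \sD(Q_k^*)\le81\vt^{1/2}\ell .
\end{equation}

A \emph{contour} is a connected component of the set of bad cells. Fix an integer $0\le m\le L/10$. Call a contour \emph{large} if its diameter is at least $m$, and \emph{small} otherwise. We now erase the small contours.

If $\sigma$ is not constant on the four cells around a vertex, all four are bad. So the edges across which $\sigma$ changes split into cycles modulo $2$, one for each contour. The cycle of a small contour bounds a set of cells inside the bounding box of that contour. Flip $\sigma$ on each of these sets, and put the symbol $*$ on all cells of large contours. Denote the resulting labelling by $\omega^m$. It has three properties.
\begin{enumerate}
\item[(a)] Adjacent cells without $*$ have the same label.
\item[(b)] A cell without $*$ that is adjacent to a cell with $*$ is good, and its label equals $\sigma$.
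\item[(c)] If $S_m$ is the number of cells with $*$, then their union has $\sD\ge\vt^{1/2}\ell S_m/121$.
\end{enumerate}
Property (a) holds because only the cycles of large contours remain. For (b), note that the cycle of a small contour does not cross a large contour or its adjacent cells. It cannot enclose them either, since its diameter is too small. Property (c) holds because each bad cell is within distance $5$ of a seed in the same contour.

Let $\varphi_m$ be the fraction of cells that lie in bounding boxes of small contours. A contour of diameter $i$ has at least $i+1$ cells, so
\begin{equation}\label{phi}
\varphi_m\le L^{-2}\sum_{i<m}(i+1)S_i .
\end{equation}
Finally, put $\bar\sigma=L^{-2}\sum_k\sigma_k$, and consider the event
\[
\mathcal I=\big\{\sD(\T)\le L^2,\quad \alpha/2\le\bar\sigma\le1-\alpha/2\big\}.
\]
If $\sD(\T)\le L^2$, there are at most $121L^2/(\vt^{1/2}\ell)$ bad cells. For large $\ell$ this is at most $\vt L^2$.

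\subsection{The contour estimate}

\begin{proposition}\label{peierls}
Let $\vt$ be small, $\ell$ large and $\delta$ small. Let $\omega$ be a labelling with $S$ symbols $*$. Then the event $\mathcal E=\mathcal I\cap\{\omega^m=\omega,\ \varphi_m\le\vt\}$ satisfies $\mathbb P(\mathcal E)\le e^{-\beta S}$.
\end{proposition}

\begin{proof}
Assume that $\mathbb P(\mathcal E)>0$, and let $\gamma$ have the law $\mathbb P(\cdot\,|\mathcal E)$. Fix $u\in(0,\ell)^2$; we will average over $u$ at the end. We paste along the shifted cells $Q'_k=Q_k+u$.

Order these cells. Let $s_k$ be the conditional entropy of $\gamma_{Q'_k}$ given the configuration in the earlier cells, and put $f_k=s_k-\mathbb EH_\gamma(Q'_k)$. By the chain rule,
\begin{equation}\label{chain}
\log Z+\log\mathbb P(\mathcal E)=\sum_kf_k .
\end{equation}
Moreover $s_k\le|\cR|\ell^2=o(\beta)$. Conditioning reduces entropy, so the restriction of $\gamma$ to any union of shifted cells has entropy at least the sum of the corresponding $s_k$.

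For $q\in\{0,1\}$, let $\cA_q$ be the set of $k$ such that $Q'_k$ lies in the union of the cells labelled $q$. Let $\cA_*$ be the set of the remaining $k$. By (a), each $Q'_k$ with $k\in\cA_*$ meets a cell labelled $*$. Hence $|\cA_*|\le4S\le4\vt L^2$. Together with the definition of $\mathcal E$, this gives
\[
a_q:=|\cA_q|/L^2\ge\alpha/4 .
\]
A \emph{side} of $\cA_q$ is a pair $(k,e)$ with $k\in\cA_q$ and $e$ an edge of $Q'_k$. It is \emph{outer} if the cell across $e$ is not in $\cA_q$, in which case that cell is in $\cA_*$. There are at most $16S$ outer sides. Let $\Sigma_q^{\rm out}$ and $\Sigma_q^{\rm all}$ be the sums of $\mathbb E\Psi_q(e,\gamma)$ over the outer sides and over all sides, respectively.

\emph{Step 1: filling the torus with one phase.} Take independent copies of $\gamma$. Translate the $j$-th copy by $\ell v_j$, where $v_1,v_2,\dots$ are independent and uniform in $(\mathbb Z/L\mathbb Z)^2$. Give the cell $Q'_k$ the index
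\[
j(k)=\min\{j:\ k-v_j\in\cA_q\}.
\]
We apply Proposition \ref{paste} for fixed $(v_j)$ and then average over $(v_j)$. Since the copies are independent, the first two terms of its right-hand side add up to at least $\sum_kf_{k-v_{j(k)}}$. The point $k-v_{j(k)}$ is uniform in $\cA_q$. So the average of this sum is $a_q^{-1}\sum_{k\in\cA_q}f_k$.

Suppose that the edge between $Q'_k$ and $Q'_{k'}$ is a seam, and put $j=j(k)$. There are two cases. In the first, the edge is an outer side for the $j$-th copy. Such sides contribute $a_q^{-1}\Sigma_q^{\rm out}$ on average. In the second, some earlier copy covers $k'$, while no earlier copy covers $k$. This event is independent of $v_j$ and has probability at most $(j-1)(1-a_q)^{j-2}\,16S/L^2$. Summing over $j$, we see that these sides contribute at most $16S\,a_q^{-2}L^{-2}\Sigma_q^{\rm all}$. Multiplying by $a_q$, we obtain
\begin{equation}\label{fill}
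a_q\log Z\ge\sum_{k\in\cA_q}f_k-\beta\Sigma_q^{\rm out}-\beta\,\frac{64S}{\alpha L^2}\,\Sigma_q^{\rm all}.
\end{equation}

\emph{Step 2: the discarded cells.} The union of the $Q'_k$ with $k\in\cA_*$ contains all cells labelled $*$, and its boundary consists of outer sides. We take $C$ in \eqref{Psi} large enough to dominate the constant of Lemma \ref{euler}. That lemma, property (c) and Lemma \ref{solvent} then give
\begin{equation}\label{disc}
\sum_{k\in\cA_*}f_k\le-\beta\,\frac{\vt^{1/2}\ell S}{121}+\beta\big(\Sigma_0^{\rm out}+\Sigma_1^{\rm out}\big)+K\beta S .
\end{equation}
Since $a_0+a_1\le1$ and $\log Z\ge0$, the term $\log Z$ cancels when we combine \eqref{chain}--\eqref{disc}:
\begin{equation}\label{comb}
\beta^{-1}\log\mathbb P(\mathcal E)\le-\frac{\vt^{1/2}\ell S}{121}+KS+K\sum_{q=0,1}\Big(\Sigma_q^{\rm out}+\frac S{L^2}\Sigma_q^{\rm all}\Big).
\end{equation}

\emph{Step 3: averaging over $u$.} For uniform $u$, the mean length of the shifted grid inside a set $B$ is $2|B|/\ell$. The mean number of edges $e$ with $x\in e^+$ is at most $KR/\ell$, for every point $x$.

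Let $(k,e)$ be an outer side of $\cA_q$. A point of $e$ lies in the closure of a cell labelled $q$, and this cell is within distance $2$ of a cell labelled $*$. By (a) and (b), $e^+$ is therefore contained in the block $Q^*$ of a good cell that has $\sigma=q$ and is adjacent to a cell labelled $*$. There are at most $8S$ such cells. By \eqref{good}, the mean of $\Sigma_q^{\rm out}$ is at most $S(K\vt^{2/3}\ell+C)$.

A cell labelled $q$ outside the boxes of small contours is good and has $\sigma=q$. By \eqref{good} and $\varphi_m\le\vt$, the set $W_q$ has area at most $K\vt^{2/3}\ell^2L^2$ inside the cells labelled $q$. Also $\sD(\T)\le L^2$. Hence the mean of $\Sigma_q^{\rm all}$ is at most $L^2(K\vt^{2/3}\ell+C)$.

The mean of the right-hand side of \eqref{comb} is thus at most
\[
-S\big(\vt^{1/2}\ell/121-K\vt^{2/3}\ell-C\big).
\]
Here $K$ depends only on $\alpha$, and $C$ does not depend on $\ell$. We fix $\vt$ so that $K\vt^{1/6}\le1/242$, and then fix $\ell$ so that the bracket is at least $1$.
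\end{proof}

\begin{proposition}\label{gap}
For small $\delta$ and every $|t|\le\sqrt\eps$, we have $\mathbb P(\mathcal I)\to0$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Put $T_m=\vt4^{-m}L^2/2$. We claim that, on $\mathcal I$, there is an $m\le K\log L$ with $S_m>T_m$. Otherwise we reach an $m$ with $T_m<1$, for which $S_m=0$ and, by \eqref{phi}, $\varphi_m\le\vt$. Then $\omega^m$ is constant, so $\bar\sigma\le\vt$ or $\bar\sigma\ge1-\vt$, which is impossible on $\mathcal I$.

For the first such $m$ we have $\varphi_m\le\vt$ by \eqref{phi}, so Proposition \ref{peierls} applies. The set labelled $*$ is a union of connected sets with at least $m+1$ cells each. At most $K^n$ connected sets of $n$ cells contain a given cell. By (a), a set of $S$ symbols $*$ can be completed to a labelling in at most $2^{8S}$ ways. Therefore, for large $\beta$,
\[
\sum_\omega e^{-\beta S(\omega)/2}\le\exp\Big(L^2\sum_{n>m}(Ke^{-\beta/2})^n\Big)\le e^{T_m},
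\]
where the sum runs over the possible values of $\omega^m$ that contain a symbol $*$. In our case $S_m\ge\max\{T_m,m+1\}$, and this maximum is at least $\frac12\log L$ for large $L$. Hence
\[
\mathbb P(\mathcal I)\le\sum_{m\le K\log L}\exp\big(-(\beta/2-1)\max\{T_m,m+1\}\big)\longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{(i)} Put $F(t)=\lim_{L\to\infty}(\beta|\T|)^{-1}\log Z$. By Lemma \ref{solvent}, $\beta F$ differs from the pressure by a constant. So $F$ is convex, and its one-sided derivatives are $\partial^\pm P$.

We have $F\ge0$. Since $\Omega\ge0$, we also have $F(0)=o(1)$. The decorated and dilated lattice $\LL$ consists of perfect disks of degree $6$ and has energy at most $K\eps$ per unit disk. Fill a large square with it and move all centres by at most $\delta^3$. By \eqref{deco}, this gives $F(t)\ge(t-K\eps)/(2\sqrt3)-o(1)$. By convexity, for small $\eps$ and $\delta$,
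\begin{equation}\label{ends}
2\sqrt3\,F'_+(-\sqrt\eps)<\alpha,\qquad 2\sqrt3\,F'_-(\sqrt\eps)>1-\alpha .
\end{equation}

Let $N_1$ be the number of unit disks. For $|t|\le\sqrt\eps$ we have $|t|N_1\le L^2/2$. Lemmas \ref{euler} and \ref{solvent}, together with $Z\ge1$, give
\[
\mathbb P\big(\sD(\T)>L^2\big)\le\exp\big(-\beta L^2(1/2-o(1))\big)\longrightarrow0 .
\]
Suppose that $\sD(\T)\le L^2$. Then all but $CL^2$ main disks are at the centre of a crystalline ball. Each of these is a unit disk and is a vertex of six triangles of $T$, of area $\sqrt3+O(\eps)$ each. Comparing $|T|$ with $\bar\sigma$ by \eqref{good}, we obtain
\[
\big|2\sqrt3\,N_1/|\T|-\bar\sigma\big|\le K\vt^{2/3}+K\eps+C/\ell^2\le\alpha/4,
\]
where the last inequality holds for small $\vt$ and large $\ell$.

If $F$ is differentiable at $t$, then $N_1/|\T|\to F'(t)$ in probability. If in addition $2\sqrt3F'(t)\in[\alpha,1-\alpha]$, then $\mathbb P(\mathcal I)\to1$, which contradicts Proposition \ref{gap}. So the monotone function $2\sqrt3F'$ takes no value in $[\alpha,1-\alpha]$ on $[-\sqrt\eps,\sqrt\eps]$. By \eqref{ends} it jumps across this interval at some point $t_c$. This proves (i), with $z_1=z_1^0e^{\beta t_c}$.

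\emph{(ii)} We return to the full mixture. The restrictions of its torus measures to a fixed bounded set have uniformly bounded densities relative to $\lambda$. So these measures have limit points in the topology of local convergence, cf.\ \cite[Chapter 4]{Geor} and \cite[Section 4]{CDKP}. The interaction has finite range, and hence the limit points are translation invariant Gibbs measures. At a point $t$ where $F$ is differentiable, their density of unit disks is $F'(t)$.

Let $t$ tend to $t_c$ through such points, from the left or from the right, and take a limit point again. The conditional laws depend continuously on $z$, uniformly in the boundary condition. We thus obtain translation invariant elements of $\mathcal G(z)$ with densities $F'_-(t_c)$ and $F'_+(t_c)$. \qed

\section{Proofs of auxiliary results}\label{s6}

\begin{proof}[Proof of Lemma \ref{junction}]
Write $\LL_\pm=\{x:a_\pm x+c_\pm\in\LL\}$ with $|a_\pm|=1$. The lattice $\LL$ is invariant under the sixth roots of unity. We may therefore assume that $a_\pm=a_0e^{\mp i\pi s/3}$ with $0\le s<1/2$. Put
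\[
\phi(x)=a_0\Big(\frac{\sin\pi(x+s)}{\sin\pi(x-s)}\Big)^{1/6},
\]
with the principal branch. For $s>0$ the ratio is a M\"obius function of $e^{2\pi ix}$, and it is negative exactly on $(-s,s)+\mathbb Z$. Thus $\phi$ is holomorphic in the upper and the lower half-plane. Between consecutive \emph{singular points} $\pm s+\mathbb Z$, its two boundary values agree up to a sixth root of unity. Let $d(x)$ be the minimum of $1$ and the distance from $x$ to the singular points. Uniformly in $s$,
\begin{equation}\label{phib}
|\phi|^{\pm1}\le Kd^{-1/6},\qquad |\phi'/\phi|\le K/d,\qquad |\phi(x)-a_\pm|\le Ke^{-2\pi|\im x|}\quad\text{for }\pm\im x\ge1 .
\end{equation}

Rescale the plane by a large factor $M$. Let $F_\pm$ be the primitives of $\phi(x/M)$ in the two half-planes for which $F_\pm(x)-a_\pm x-c_\pm\to0$ as $\pm\im x\to\infty$. Remove the balls of radius $\vt M$ about the rescaled singular points; we call them \emph{holes}. We make two corrections.

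First, let $I$ be an interval between consecutive singular points. Analytic continuation across $I$ gives $F_+=\omega_IF_-+k_I$, with $\omega_I^6=1$ and a constant $k_I$. Choose $e_I$ with $|e_I|\le2$ and $k_I+e_I\in\LL$. In the vertical strip above $I$, add $e_I\psi(\im x/(\vt M))$ to $F_+$. Here $\psi$ is smooth, equals $1$ on $(-\infty,1/4]$ and vanishes on $[1/2,\infty)$. The resulting discontinuities lie well inside the holes. Near $I$ the two maps now differ by a symmetry of $\LL$.

Second, let $H_0$ be large. In the strips $H_0M\le\pm\im x\le(H_0+1)M$, interpolate smoothly between $F_\pm$ and $a_\pm x+c_\pm$, and use the latter map beyond. Put $w=(H_0+2)M$.

The two corrections change the differentials by at most $K/(\vt M)+Ke^{-2\pi H_0}$. As centres we take the points outside the holes that the corrected maps send into $\LL$. This definition is consistent across the real axis.

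Choose $K_0$ so that $2r_-\le1/|\phi(x/M)|\le r_+/2$ outside the holes, which is possible by \eqref{phib}. Let $x$ be a centre. In the ball of radius $10r_+$ about $x$, the corrected map is $C^1$-close to a similarity with ratio $|\phi(x/M)|$. The error tends to $0$ uniformly as $H_0,M\to\infty$. So in this ball the centres are arbitrarily close to the points of a triangular lattice of spacing $2/|\phi(x/M)|$, apart from those removed with the holes. Give $x$ a radius from $\cR_0$ within $\rho/20$ of $1/|\phi(x/M)|-\rho/4$. Adjacent lattice points then have gaps in $[\rho/4,3\rho/4]$, and all other gaps are at least $r_->4\rho$. This proves (i) and (ii).

A disk $x$ has fewer than six small gaps only if an adjacent lattice point lies in a hole. The ball of radius $4r_x$ about $x$ then contains an arc of length at least $r_x\ge r_-$ of the circle bounding that hole. These balls have bounded overlap, since nearby radii are almost equal. Each hole therefore accounts for at most $K\vt M/r_-\le K\vt^{5/6}M$ such disks. This gives (iii).
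\end{proof}

\begin{proof}[Proof of Lemma \ref{band}]
For large $u$, the keys are much smaller than all radii in $\cR'$, and their radii differ by a factor at most $1+3\eta$. By \eqref{three}, a key has at most two walls, and neighbouring bridges have the same walls. Seen from the centre of a key, two neighbours are at least $59^\circ$ apart, a neighbour and a wall at least $89^\circ$, and two walls at least $179^\circ$. This gives the bounds $6,4,2$ in (i).

Consider next exact tangencies. Let two walls have curvatures $\kappa,\kappa'$ and inversive distance $I\ge1$, where $I=1$ means that they are tangent. Let two mutually tangent disks of curvatures $k,k'$ be tangent to both walls. Then
\begin{equation}\label{desc}
(k-k')^2+\frac{I-1}2(k+k')^2+\frac{2(\kappa-\kappa')^2}{1+I}=2(\kappa+\kappa')(k+k').
\end{equation}
This is a form of the Descartes circle theorem, cf.\ \cite{LMW}. To derive it, represent circles by unit vectors in Minkowski space $\mathbb R^{3,1}$. The curvature of a circle is its product with a fixed null vector. The Gram matrix $G$ of our four circles has diagonal entries $1$, entry $-I$ for the two walls, and all other entries $-1$. It is invertible, so the vector $\mathbf k=(\kappa,\kappa',k,k')$ satisfies $\mathbf k^{T}G^{-1}\mathbf k=0$. This is \eqref{desc}.

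For tangent walls of radii $a,b$, the larger root of \eqref{desc} is $k'=k+s+2\sqrt{sk+1/(ab)}$. It sends $k_i$ to $k_{i+1}$, which gives the two chains. A small disk of radius $r$ in the cusp lies at distance approximately $2\sqrt{r/s}$ from the point of tangency, which gives their location.

Now let the walls form any other pair, and put $s'=\kappa+\kappa'$. Suppose that $k=k_i$ and $k'=k_{i+m}$ with $m\ge0$, and put $y=2(u+i)+m$. Then
\[
k'-k=smy,\qquad k+k'=\tfrac s2(y^2+m^2)-\tfrac2{abs}\le sy^2 .
\]
From \eqref{desc} we get $m^2\le2s'/s$. For fixed $m$, \eqref{desc} is a polynomial equation in $y$. If $I>1$, it has degree $4$. If $I=1$, the coefficient of $y^2$ is $s(sm^2-s')$, which is non-zero by \eqref{generic}. So there are at most four solutions for each $m$.

For given walls, each radius occurs in at most two bridges. Hence there are at most $16(1+\sqrt{2s'/s})$ tangent pairs of bridges, and at most as many inner keys. This bound depends only on $\cR'$. For the walls $a,b$ there are at most $2n$ bridges in all.

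These bounds persist for a small positive tolerance. Otherwise, counterexamples with tolerances tending to zero would converge along a subsequence to a counterexample with exact tangencies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{euler}]
By \eqref{dec}, it suffices to prove that
\begin{equation}\label{eu}
\sum_{x\in\Lambda}\big(3-\tfrac12\deg x\big)\ge\tfrac18\sum_{x\in\Lambda}b_x-C\,\#\{\text{imperfect disks in }(\partial\Lambda)^+\}-C\eps|(\partial\Lambda)^+| ,
\end{equation}
where the sums run over main disks. We may assume that $\Lambda$ is a bounded subset of the plane. The case of the torus follows by taking $n\times n$ periods, dividing by $n^2$ and letting $n\to\infty$.

Take the graph of linked pairs on a large box containing $\Lambda^+$, and add three distant vertices that enclose it. Complete it to a triangulation by straight edges. Call the original edges \emph{real} and the added ones \emph{virtual}. To a corner of a triangle, with angle $\theta$ and with $i\in\{0,1,2\}$ virtual sides, assign the weight
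\[
\frac{3\theta}{2\pi}-\frac12+\frac i4 .
\]
The weights at a vertex $x$ sum to $3-\frac12\deg x$. We regroup by triangles the weights of the corners that lie in $\Lambda$.

Call a triangle \emph{cut} if it has a real side with an endpoint in $\Lambda$, and a vertex outside $\Lambda$ within distance $3r_+$ of an endpoint of that side. Real edges have length at most $3r_+$. So a triangle that is not cut is of one of three kinds.
\begin{itemize}
\item It has no real side with an endpoint in $\Lambda$. Its corners in $\Lambda$ then have non-negative weights.
\item All its vertices lie in $\Lambda$. The weights then sum to half the number of virtual sides.
\item It has exactly one real side, with both endpoints in $\Lambda$, and its third vertex lies outside $\Lambda$. The real side is the shortest one, so the two angles at its ends add up to at least $2\pi/3$. The two weights then sum to at least $1/2$.
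\end{itemize}
Thus every such triangle contributes a non-negative amount. If it is not a face of the original graph, it contributes at least $1/4$ for each real side with an endpoint in $\Lambda$. This gives the first term on the right of \eqref{eu}, apart from edges that border cut triangles.

A cut triangle contributes at least $-1$, and there are at most $C$ of them per unit area of $(\partial\Lambda)^+$. Suppose that there is no imperfect disk within distance $10r_+$ of its real side. Then it is a face of the original graph with angles $\pi/3+O(\eps)$, and it contributes $O(\eps)$. Each imperfect disk is that close to at most $C$ real edges. This proves \eqref{eu}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{solvent}]
We use the Mayer expansion, see \cite[Chapter 4]{Ru69} and \cite{Pen}. If $4\pi e\zeta\delta^2<1$, then the partition function of the solvent with centres in $\Lambda$ satisfies
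\[
\log Z_{\rm solv}(\Lambda)=\sum_{n\ge1}\frac{\zeta^n}{n!}\int_{\Lambda^n}\varphi_n(y_1,\dots,y_n)\,dy_1\cdots dy_n .
\]
Here $\varphi_1=1$, and $|\varphi_n|$ is at most the number of spanning trees of the graph with edges $|y_i-y_j|<2\delta$. Write the right-hand side as $\int\mathbf 1\{\xi\subset\Lambda\}\,\mathfrak m(d\xi)$, where $\mathfrak m$ is a signed measure on clusters $\xi$. By Cayley's formula, the clusters of size $n$ have $|\mathfrak m|$-mass at most $\zeta(K\zeta\delta^2)^{n-1}$ per unit area of $y_1$. In our case $\zeta\delta^2=\delta^{1/4}$.

A disk $x\in\gamma$ excludes the solvent centres from the ball $B_x$ of radius $r_x+\delta$. Let $N(\xi)$ be the number of these balls that meet $\xi$. Since $\mathbf 1\{N\ge1\}=N-(N-1)_+$,
\[
\log\frac{Z_{\rm solv}(\T\setminus\bigcup_xB_x)}{Z_{\rm solv}(\T)}=-\sum_x\mathfrak m\{\xi\text{ meets }B_x\}+\int(N-1)_+\,d\mathfrak m .
\]
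As $L\to\infty$, the term $\mathfrak m\{\xi\text{ meets }B_x\}$ tends to a number $\tau_r$ that depends only on $r=r_x$. We take $e^{\tau_r-\beta\mu_r}$ as the activity of the radius $r$; for $r=1$ this defines $z_1^0$. The finite volume correction is a constant per disk, and we include it in $E_x$.

By \eqref{three}, no point lies in three of the balls $B_x$. So the clusters of size $1$ contribute $\zeta\sum_{\{x,y\}}|B_x\cap B_y|$ to the last integral. The lens $B_x\cap B_y$ has thickness $(2\delta-g(x,y))_+$, and hence
\[
\zeta|B_x\cap B_y|=\tfrac43\,\zeta\sqrt2\,e(r_x,r_y)\,\big(2\delta-g(x,y)\big)_+^{3/2}\,(1+o(1))=\beta V(x,y)(1+o(1)).
\]
Each disk is involved in a bounded number of such pairs. We divide each error equally between $\beta E_x$ and $\beta E_y$.

Finally, the clusters of size $n\ge2$ contribute
\[
-\int\mathbf 1\{\xi\text{ meets }B_x\}\,(1-1/N)\,d\mathfrak m
\]
to $\beta E_x$. The integrand vanishes unless $y_1$ is within distance $2n\delta$ of the disk $x$ and of some other disk. The set of such $y_1$ has area $O(n^2\delta^{3/2})$, with a constant that depends only on the non-solvent radii. Indeed, for $2n\delta\le1$ it is a bounded union of lenses of area $O((n\delta)^{3/2})$. For $2n\delta>1$ its area is $O((n\delta)^2)$. The contribution is therefore at most
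\[
O(\zeta\delta^{3/2})\sum_{n\ge2}n^2(K\delta^{1/4})^{n-1}=o(\beta).
\]
If two packings agree within distance $d\ge10r_+$ of $x$, only clusters with $n\ge d/(4\delta)$ contribute to the difference. The same series then gives the bound $o(\beta)e^{-d}$.
\end{proof}

\end{document}
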